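# The G-closure of three isotropic conductors in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all effective conductivities that can be obtained by mixing three isotropic materials in the plane in prescribed proportions. This set is the constraint of the problem that total variation regularized three-material design approximates as the regularization vanishes. For all conductivities and volume fractions, it consists of rotated laminates with two orthogonal layering directions, and we compute its supporting energies explicitly. In particular, we obtain the optimal bounds for isotropic three-phase composites, which involve an elliptic integral. The lower bounds are found by integrating the translation method over its parameter, using two inequalities proved by means of an obstacle problem.

## 1 Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain and $0<\sigma_1<\sigma_2<\sigma_3$. Given loads $f_k\in L^2(\Omega)$ and targets $\bar v_k\in L^2(\Omega)$, consider the design problem

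$$
\left\{\begin{aligned}
&\min_{u\in BV(\Omega;\{\sigma_1,\sigma_2,\sigma_3\})}\ \frac12\sum_{k=1}^n\|v_k-\bar v_k\|_{L^2(\Omega)}^2+\alpha\int_\Omega g(u)+\beta\,\mathrm{TV}(u)\\
&\text{s.t.}\quad-\operatorname{div}(u\nabla v_k)=f_k\ \text{ in }\Omega,\qquad v_k=0\ \text{ on }\partial\Omega,
\end{aligned}\right.\tag{P$_\beta$}
$$

where $g(\sigma_i)$ is the price of the $i$-th material. This is the problem of Clason, Kruse and Kunisch [9], with several loads and with designs restricted to the prescribed values. The total variation restores existence and is meant to change the design as little as possible. As $\beta\to0$, minimizers may form composites. To know the limit problem, one therefore needs the set $G_\theta$ of effective tensors of all composites with volume fractions $\theta$, called the G-closure.

For two materials, $G_\theta$ was found by Lurie and Cherkaev [16] and by Murat and Tartar [22]. For three materials the problem has remained open even in the plane. The Hashin–Shtrikman bounds [14] are attained for a range of volume fractions [1, 11, 17], but they cannot always be optimal, since they depend on $\sigma_1$ even when that material is absent. Nesi [20] improved them by using the positivity of the Jacobian of the potentials; see also [4].

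The closest works are those of Cherkaev [7] on isotropic composites and of Cherkaev and Zhang [8] on anisotropic composites with $\sigma_3=\infty$. The latter match bounds with laminates in all but one parameter region. For finite $\sigma_3$, [7] states algebraic bounds based on pointwise restrictions on the optimal fields. Our isotropic bound has a different form; we do not use the results of [7] and make no formula-by-formula comparison. For the general question of whether laminates suffice we refer to [19], and for recent work on multiphase design to [12].

We determine $G_\theta$ for all $\sigma_i$ and $\theta$. The extremal laminates we construct have in general infinite rank: a laminate of the first and third materials is alternately layered, in orthogonal directions, with infinitesimal amounts of two materials. Along this process the parameter of the translation method varies continuously. Our lower bound is accordingly an integral over this parameter, and the main difficulty is to prove Jensen's inequality for its integrands. We do so with a vector-valued partial balayage. Partial balayage is classical [13]. The idea of using an obstacle problem in place of a stopping time is taken from the weak-type estimate of Ouyang, Spector and Stockdale [21].

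Section 2 states the results. Section 3 proves the two integral inequalities, and Section 4 constructs minorants and matching laminates. The relaxed energy is computed in Section 5. Section 6 derives the G-closure, the isotropic bounds and the limit of $(\mathrm P_\beta)$.

## 2 Problem statement and preliminary results

### 2.1 Composites and laminates

We write $\langle\cdot\rangle$ for the mean over a period cell and $\Theta\subset\mathbb R^3$ for the simplex of volume fractions. A *composite* is a measurable $\mathbb Z^2$-periodic function $\sigma$ with values in $\{\sigma_1,\sigma_2,\sigma_3\}$. Its effective tensor is given by
$$
e\cdot\sigma^*e=\min_{\phi\text{ periodic}}\langle\sigma|e+\nabla\phi|^2\rangle .
$$
Let $G$ be the closure of the set of pairs $(\sigma^*,\theta)$, and let $G_\theta$ be its section at $\theta$.

Let $L\subset(0,\infty)^2\times\Theta$ be the smallest closed set that contains the pure materials $(\sigma_i,\sigma_i,e_i)$ and is convex both in the coordinates $(1/a,b,\theta)$ and in the coordinates $(a,1/b,\theta)$. These two convexity properties describe the layering of tensors $\operatorname{diag}(a,b)$ normal to the first and to the second axis. The set $L$ is compact and symmetric in $a,b$.

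We use three classical facts [3, 18].

* **(H1)** If $(a,b,\theta)\in L$, then $G_\theta$ contains every symmetric matrix with eigenvalues $a,b$.
* **(H2)** The eigenvalues of every element of $G_\theta$ lie between $\underline\sigma=(\sum\theta_i/\sigma_i)^{-1}$ and $\overline\sigma=\sum\theta_i\sigma_i$.
* **(H3)** If $\sigma^*$ has eigenvalues $a,b$, then $(1/\sigma)^*$ has eigenvalues $1/a,1/b$.

For $\gamma\in\mathbb R^3$, define the energy of the best laminate by
$$
R(x,y)=R_\gamma(x,y)=\min_{(a,b,\theta)\in L}\big(ax^2+by^2+\gamma\cdot\theta\big).
$$
This function is computed explicitly in Theorem 5.1.

### 2.2 Main results

**Theorem 2.1.** *Let $\theta\in\Theta$, and let $A$ be symmetric with eigenvalues $a,b>0$. The following are equivalent.*

1. *$A\in G_\theta$.*
2. *$(a,b,\theta)\in L$.*
3. *We have $a,b\in[\underline\sigma,\overline\sigma]$ and*
$$
ax^2+by^2+\gamma\cdot\theta\ge R_\gamma(x,y)\qquad\text{for all }x,y\ge0,\ \gamma\in\mathbb R^3,\tag{2.1}
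$$
*and (2.1) also holds when $a$, $b$ and the $\sigma_i$ are replaced by their reciprocals.*

For isotropic composites the result takes a simpler form. For $0\le s\le\sigma_1$ and $s\le t\le\sigma_2$, put
$$
N(s)=\sigma_1+\sigma_3-\sigma_2-\frac{\sigma_2(\sigma_2-\sigma_1)(\sigma_3-\sigma_2)}{\sigma_2^2-s^2},\qquad
\frac1{\Lambda(s)}=\frac{\sigma_3-\sigma_2}{\sigma_3-\sigma_1}\Big(1-\frac{(\sigma_2-\sigma_1)N(s)}{\sigma_1\sigma_3+s^2}\Big),
$$
$$
\Phi(s,t)=\arctan\left(\frac{\sigma_1-s}{\sigma_1+s}\sqrt{\frac{(\sigma_2+s)(\sigma_3-s)}{(\sigma_2-s)(\sigma_3+s)}}\right)-\int_s^t\frac{(\sigma_3-\sigma_2)\,dr}{2\sqrt{(\sigma_2^2-r^2)(\sigma_3^2-r^2)}} .
$$
Lemma 4.3 shows that $\Phi(\cdot,\sigma_2)$ is strictly decreasing and has a zero $s_0\in(0,\sigma_1)$. Hence, for $s\in[s_0,\sigma_1]$, the equation $\Phi(s,t)=0$ has a unique solution $t(s)\in[s,\sigma_2]$. It depends continuously on $s$, with $t(s_0)=\sigma_2$ and $t(\sigma_1)=\sigma_1$.

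**Theorem 2.2.** *The isotropic elements of $G_\theta$ are exactly the matrices $aI$ with $\sigma_L\le a\le\sigma_U$, where*
$$
\sigma_L=\max_{s_0\le s\le\sigma_1}\left\{\Big(\frac{m}{\sigma_2+t}+\frac{1-m}{\sigma_3+t}\Big)^{-1}-t\right\},\qquad t=t(s),\quad m=\theta_2+\Lambda(s)\theta_1,\tag{2.2}
$$
*and $1/\sigma_U$ is the value of $\sigma_L$ for the conductivities $(1/\sigma_3,1/\sigma_2,1/\sigma_1)$ and fractions $(\theta_3,\theta_2,\theta_1)$.*

The term $s=\sigma_1$ in (2.2) is the Hashin–Shtrikman bound. As $\sigma_3\to\infty$, the integral becomes elementary and $\Phi=0$ gives $\Lambda=(\sigma_2+t)/(2\sigma_1)$, which is Nesi's bound.

### 2.3 Energies and test functions

Set
$$
W_k(x,y)=\sigma_k(x^2+y^2)+\gamma_k,\qquad W=\min_kW_k .
$$
Let $Q(x,y)=Q_\gamma(x,y)$ be the infimum of $ax^2+by^2+\gamma\cdot\theta$ over all composites, where $a,b$ are the eigenvalues of $\sigma^*$ in either order. By (H1), $Q\le R\le W$. Our main task is to show $Q=R$. Both functions are symmetric in $x,y$, continuous in $(x,y,\gamma)$ and nondecreasing in $\gamma$. It therefore suffices to work in the sector $\Sigma=\{x\ge y\ge0\}$.

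**Lemma 2.3.**

1. *$R$ is convex in $x$ and in $y$ separately.*
2. *The set $S_k=\{(x,y)\in[0,\infty)^2:Q=W_k\}$ is convex in the variables $(x^2,y^2)$. The set $S_1$ is stable under increasing either coordinate, and $S_3$ under decreasing either coordinate.*

*Proof.* The function $ax^2$ is jointly convex in $(x,1/a)$, and $L$ is convex in $(1/a,b,\theta)$. This gives convexity in $x$, and convexity in $y$ follows by symmetry. The function $Q-W_k$ is nonpositive and concave in $(x^2,y^2)$. Since $a,b\in[\sigma_1,\sigma_3]$, it is nondecreasing for $k=1$ and nonincreasing for $k=3$. ∎

We write a matrix $E\in\mathbb R^{2\times2}$ in complex form as $E\zeta=z\zeta+w\bar\zeta$ and put
$$
x=|z|+|w|,\qquad y=|z|-|w| .
$$
Then $|E|^2=x^2+y^2$ and $\det E=xy$. In this way functions of $(x,y)$ become functions of $E$. For $E=DU$ we have $z=\partial U$ and $w=\bar\partial U$.

A continuous function $F$ is called *admissible* if $\langle F(DU)\rangle\ge F(\langle DU\rangle)$ for every smooth orientation-preserving diffeomorphism $U$ of the plane with periodic gradient. Constants, $\pm\det$, $|z|$ and $|w|$ are admissible, as are positive combinations of admissible functions.

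**Lemma 2.4.** *If $F$ is admissible and $F\le W$ on $\Sigma$, then $F\le Q$ on $\Sigma$.*

*Proof.* By continuity we may take $x\ge y>0$. Given a composite $\sigma$, choose a rotation $O$ such that $E_0=\operatorname{diag}(x,y)O$ satisfies $\operatorname{tr}(E_0\sigma^*E_0^T)=ax^2+by^2$. Let $\sigma^n$ be mollifications of $\sigma$. Let $U_n$ solve $\operatorname{div}(\sigma^n\nabla U_n)=0$ componentwise, with periodic gradient of mean $E_0$.

For smooth periodic conductivities in the plane and $\det E_0>0$, such a map is an orientation-preserving diffeomorphism [2]. Indeed, critical points of $e\cdot U_n$ are isolated and have negative index, while their indices sum to zero on the torus. So $U_n$ is a proper local diffeomorphism.

The gradients $DU_n$ converge in $L^2$ to the corresponding field $DU$ for $\sigma$. Hence
$$
F(E_0)\le\langle W(DU_n)\rangle\to\langle W(DU)\rangle\le\langle\sigma|DU|^2\rangle+\gamma\cdot\theta=ax^2+by^2+\gamma\cdot\theta .\qquad∎
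$$

## 3 Two integral inequalities

In this section, $U$ is a smooth map whose gradient $(z,w)$ is periodic with respect to some lattice and has mean $(z_0,w_0)$.

**Lemma 3.1.** *Let $r>|w_0|$. There are a periodic measurable set $Z$ and a periodic gradient $(z',w')\in L^2$ with mean $(z_0,w_0)$ such that*

1. *$(z',w')=(z,w)$ and $|w|\le r$ a.e. outside $Z$;*
2. *$|w'|=r$ a.e. on $Z$, and $\langle|w|1_Z\rangle\ge r\langle1_Z\rangle$.*

*Proof.* Minimize
$$
\big\langle\tfrac12|\nabla v|^2+r|v|-\operatorname{Re}(\bar wv)\big\rangle
$$
over periodic complex-valued $v\in H^1$. This convex functional is coercive, because
$$
|\langle\bar wv\rangle|\le|w_0|\langle|v|\rangle+C\|\nabla v\|_{L^2}.
$$
A minimizer satisfies
$$
-\Delta v+\mu=w,\qquad|\mu|\le r,\qquad\mu=rv/|v|\ \text{ on }Z:=\{v\ne0\}.
$$
In particular $v\in H^2$. Let $(z',w')$ be the gradient of $U+4\partial v$, so that $w'=w+\Delta v=\mu$. Outside $Z$, we have $\nabla v=0$ a.e. and therefore $D^2v=0$ a.e. This proves the first assertion.

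The map $v\mapsto v/\sqrt{|v|^2+\varepsilon^2}$ is the gradient of a convex function. Integration by parts therefore gives
$$
\Big\langle\operatorname{Re}\frac{(w-\mu)\bar v}{\sqrt{|v|^2+\varepsilon^2}}\Big\rangle\ge0 .
$$
Letting $\varepsilon\to0$ yields $\langle|w|1_Z\rangle\ge r\langle1_Z\rangle$. ∎

**Proposition 3.2.** *Let $p>q$ and $p+q\ge0$. The function*
$$
g_{p,q}=(p-x)^+(y-q)^++(p-q)|w|
$$
*satisfies $\langle g_{p,q}(DU)\rangle\ge g_{p,q}(\langle DU\rangle)$.*

*Proof.* Put $r=(p-q)/2$ and $d=(p+q)/2$. Then
$$
(p-x)(y-q)=(r-|w|)^2-(|z|-d)^2,
$$
and both factors are positive exactly when $r-|w|>\big||z|-d\big|$. If this condition fails at $(z_0,w_0)$, the claim follows from $g_{p,q}\ge2r|w|$ and Jensen's inequality.

Otherwise $|w_0|<r$, and Lemma 3.1 applies. Choose $\hat d\in\mathbb C$ with $|\hat d|=d$ and $|z_0-\hat d|=\big||z_0|-d\big|$. Whenever $|w|\le r$, we have
$$
g_{p,q}\ge2r|w|+(r-|w|)^2-(|z|-d)^2\ge r^2+|w|^2-|z-\hat d|^2 .
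$$
Outside $Z$, the right side equals $r^2+|w'|^2-|z'-\hat d|^2$. On $Z$,
$$
\langle g_{p,q}1_Z\rangle\ge2r\langle|w|1_Z\rangle\ge2r^2\langle1_Z\rangle\ge\big\langle(r^2+|w'|^2-|z'-\hat d|^2)1_Z\big\rangle .
$$
Parseval's identity gives $\langle|z'-z_0|^2\rangle=\langle|w'-w_0|^2\rangle$. Adding the two contributions, we obtain
$$
\langle g_{p,q}(DU)\rangle\ge r^2+|w_0|^2-|z_0-\hat d|^2=g_{p,q}(\langle DU\rangle).\qquad∎
$$

**Remark 3.3.** The function $g_{1,-1}-1$ is the one in Šverák's conjecture discussed in [5], which implies Iwaniec's conjecture on the norm of the Beurling transform. We claim no priority for this special case.

The second inequality follows by passing to the inverse map, as in Ball's involution [6].

**Proposition 3.4.** *For $p\ge q>0$, the function*
$$
k_{p,q}=(x-p)^+(y-q)^++(p+q)|z|
$$
*is admissible.*

*Proof.* Let $U$ be a diffeomorphism as in the definition of admissibility, with $\langle DU\rangle=E_0$. The complex conjugate $V$ of $U^{-1}$ has a periodic gradient, whose mean is the conjugate of $E_0^{-1}$. If $DU$ has coordinates $(x,y)$ at a point, then $DV$ has coordinates $(1/y,-1/x)$ at its image. Consequently
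$$
g_{1/q,-1/p}(DV\circ U)\,\det DU=\frac{k_{p,q}(DU)}{pq},
$$
and the same identity holds for the means. Apply Proposition 3.2 to $V$ and change variables. ∎

## 4 Minorants and laminates

Throughout this section $\gamma_1>\gamma_2>\gamma_3$, and
$$
\lambda=\frac{\gamma_1-\gamma_3}{\gamma_2-\gamma_3}.
$$
The translation method uses bilinear functions
$$
B(x,y)=c_0+c_+(x+y)+c_-(x-y)-2txy ,
$$
which are admissible when $c_\pm\ge0$. For $0\le t<\sigma_k$, completing the square gives
$$
W_k-B=\gamma_k-H(\sigma_k)+\sigma_k(\xi^2+\eta^2)+2t\xi\eta,\qquad(\xi,\eta)=(x,y)-P_k,\tag{4.1}
$$
where $P_k=(x_k,y_k)$ and $H$ are defined by
$$
x_k\pm y_k=\frac{c_\pm}{\sigma_k\pm t},\qquad H(\sigma)=c_0+\frac{c_+^2}{2(\sigma+t)}+\frac{c_-^2}{2(\sigma-t)} .\tag{4.2}
$$
We say that $B$ *touches* $W_k$ if $H(\sigma_k)=\gamma_k$. In that case $B\le W_k$ on $\mathbb R^2$, with equality at $P_k$.

### 4.1 Two materials

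For $i<j$ and $0\le t<\sigma_i$, let $B^{ij}_t$ be the function touching $W_j$ with
$$
c_\pm=\kappa(\sigma_i\pm t)(\sigma_j\pm t),\qquad\kappa^2=\frac{\gamma_i-\gamma_j}{(\sigma_j-\sigma_i)(\sigma_i\sigma_j+t^2)} .
$$
By (4.2) it also touches $W_i$, and
$$
P_j=(\kappa\sigma_i,\kappa t),\qquad P_i=(\kappa\sigma_j,\kappa t).
$$
Denote the horizontal segment $[P_j,P_i]$ by $I^{ij}_t$. Its height $\kappa t$ increases with $t$.

We extend these definitions to $t=\sigma_i$ by continuity. Then $c_-=0$, and $B^{ij}_{\sigma_i}=W_i$ on the line $x+y=\kappa(\sigma_i+\sigma_j)$. With this value of $\kappa$, set
$$
T^{ij}=\{\kappa\sigma_i\le y\le x,\ x+y\le\kappa(\sigma_i+\sigma_j)\}.
$$

**Lemma 4.1.**

1. *$R\le B^{ij}_t$ on $I^{ij}_t$, and $R\le B^{ij}_{\sigma_i}$ on $T^{ij}$.*
2. *The function $\Lambda$ is strictly decreasing on $[0,\sigma_1]$ and exceeds $1$. Moreover, $B^{13}_s\le W_2$ if and only if $\lambda\le\Lambda(s)$, and $B^{13}_s$ touches $W_2$ if and only if $\lambda=\Lambda(s)$.*

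*Proof.* The first assertion follows from $R\le W$ and separate convexity. For $T^{ij}$, use the vertical segments from $I^{ij}_{\sigma_i}$ to the line above.

For $B^{13}_s$, the second divided difference of $H$ at $\sigma_1,\sigma_2,\sigma_3$ equals
$$
\frac{\kappa^2}2\sum_\pm\frac{(\sigma_1\pm s)(\sigma_3\pm s)}{\sigma_2\pm s}=\kappa^2N(s).
$$
Newton's interpolation formula then gives $H(\sigma_2)-\gamma_3=(\gamma_1-\gamma_3)/\Lambda(s)$. As $H$ is decreasing, $\Lambda>1$. As $N$ is positive and decreasing, $\Lambda$ is strictly decreasing. The remaining claims follow from (4.1). ∎

### 4.2 Three materials

Suppose now that $\lambda=\Lambda(s)$ with $0<s<\sigma_1$. Then $B^{13}_s$ touches all three $W_k$, and its contact points satisfy $x_3<x_2<x_1$ and $y_1=y_3=:y_*>0$.

We continue $B^{13}_s$ along two *branches*, indexed by $i\in\{1,3\}$, on which contact with $W_i$ and $W_2$ is kept. For $0\le t<\min(\sigma_i,\sigma_2)$, put
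$$
\Delta_\pm=\sqrt{(\sigma_i\pm t)(\sigma_2\pm t)},\qquad\rho^2=\frac{2(\gamma_2-\gamma_i)}{\sigma_i-\sigma_2},
$$
and let $B_t$ be the function touching $W_2$ with
$$
c_+=\rho\Delta_+\cos\varphi,\qquad c_-=\rho\Delta_-\sin\varphi,\qquad\varphi'(t)=-\frac{\sigma_i-\sigma_2}{2\Delta_+\Delta_-} .\tag{4.3}
$$
By (4.2), $B_t$ also touches $W_i$. The initial value $\varphi(s)\in(0,\pi/2)$ is fixed by requiring $B_s=B^{13}_s$. For $i=3$ this gives $\varphi(t)=\Phi(s,t)$.

We write $P_2(t)$ and $P_i(t)$ for the contact points and define
$$
C_t=(x_2(t),y_i(t)),\qquad\psi=\arctan(\Delta_-/\Delta_+).
$$

**Lemma 4.2.** *On both branches,*
$$
\partial_tB_t(x,y)=-2(x-x_2)(y-y_i),\qquad c_+'=y_i+x_2,\qquad c_-'=y_i-x_2,\tag{4.4}
$$
$$
x_2'=-\frac{\sigma_2(y_2-y_i)}{\sigma_2^2-t^2},\qquad y_2'=-\frac t{\sigma_2}x_2',\qquad y_i'=\frac{\sigma_i(x_2-x_i)}{\sigma_i^2-t^2},\tag{4.5}
$$
$$
(\varphi-\psi)'=\frac{\sigma_i(\sigma_2^2-t^2)}{\Delta_+\Delta_-(\sigma_i\sigma_2+t^2)}>0 .\tag{4.6}
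$$

*Proof.* Differentiating (4.3) and comparing with (4.2), we find
$$
c_\pm'=\frac{\Delta_\pm'}{\Delta_\pm}c_\pm\pm\frac{\sigma_i-\sigma_2}{2\Delta_\mp^2}c_\mp=y_i\pm x_2 .
$$
This gives the first identity in (4.4) up to a constant. The constant is zero because $\min(W_2-B_t)=0$ for all $t$, so that $\partial_tB_t$ vanishes at $P_2(t)$.

For (4.5), differentiate the equations
$$
\sigma_kx_k+ty_k=\tfrac12(c_++c_-),\qquad tx_k+\sigma_ky_k=\tfrac12(c_+-c_-),\qquad k\in\{2,i\}.
$$
Finally, (4.6) follows from
$$
\psi'=-\frac{(\sigma_i+\sigma_2)(\sigma_i\sigma_2-t^2)}{2\Delta_+\Delta_-(\sigma_i\sigma_2+t^2)}.\qquad∎
$$

From (4.2) we also have
$$
x_2-x_i=\frac{(\sigma_i-\sigma_2)\rho}2\Big(\frac{\cos\varphi}{\Delta_+}+\frac{\sin\varphi}{\Delta_-}\Big),\qquad
y_2-y_i=\frac{(\sigma_i-\sigma_2)\rho}2\Big(\frac{\cos\varphi}{\Delta_+}-\frac{\sin\varphi}{\Delta_-}\Big).\tag{4.7}
$$
Where $\varphi=\psi$, the ratio $c_-/c_+$ equals $\Delta_-^2/\Delta_+^2$. There $B_t$ is the two-material function $B^{12}_t$ or $B^{23}_t$, and $C_t=P_2(t)$. The next lemma determines where the branches end.

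**Lemma 4.3.**

1. *On branch 1, $\varphi-\psi$ has a unique zero $\tau_1\in(0,s)$. It depends continuously on $s$, and tends to $0$ as $s\to0$ and to $\sigma_1$ as $s\to\sigma_1$.*
2. *The function $\omega(s)=\Phi(s,\sigma_2)$ is strictly decreasing and has a zero $s_0\in(0,\sigma_1)$.*
3. *If $s<s_0$, then on branch 3 we have $\varphi>0$, and $\varphi-\psi$ has a unique zero $\tau_3\in(s,\sigma_2)$. It increases continuously from $0$ to $\sigma_2$ as $s$ runs from $0$ to $s_0$.*
4. *If $s>s_0$, then on branch 3 we have $\varphi<\psi$, and $\varphi$ has the unique zero $\tau_3=t(s)\in(s,\sigma_2)$.*

*Proof.* Let $\{i,k\}=\{1,3\}$. At $t=s$,
$$
\frac{\tan\varphi}{\tan\psi}=\frac{(\sigma_k-s)(\sigma_2+s)}{(\sigma_k+s)(\sigma_2-s)} .
$$
Thus $\varphi(s)>\psi(s)$ on branch 1 and $\varphi(s)<\psi(s)$ on branch 3.

On branch 1,
$$
\tan^2\varphi(s)=\frac{(\sigma_1-s)(\sigma_2+s)}{(\sigma_1+s)(\sigma_2-s)}\Big(\frac{\sigma_3-s}{\sigma_3+s}\Big)^2<1 .
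$$
Since $\varphi$ is increasing, $\varphi(0)<\pi/4=\psi(0)$. Now (4.6) gives existence, uniqueness and continuity of $\tau_1$. As $s\to\sigma_1$, we have $\psi(\tau_1)\le\varphi(s)\to0$, which forces $\tau_1\to\sigma_1$.

For the second assertion, we compare branch 3 with the family $B^{13}_t$. The derivative $\partial_tB^{13}_t$ vanishes at both ends of $I^{13}_t$. At $t=s$ it therefore equals $-2(x-X)(y-y_*)$, where
$$
X=\tfrac12(c_+-c_-)'=\frac{\kappa\sigma_1\sigma_3(\sigma_1+\sigma_3)}{\sigma_1\sigma_3+s^2}\ge\kappa\sigma_3=x_1>x_2 .
$$
So $c_\pm'=y_*\pm X$ for this family. By (4.4), the ratio $c_-/c_+$ has a strictly smaller derivative along $B^{13}_t$ than along branch 3. This says that $\frac d{ds}\Phi(s,s)<\partial_t\Phi(s,s)$, that is, $\omega'(s)<0$.

We have $\omega(\sigma_1)<0$ by inspection. Also $\omega(0)>0$ by (4.6), because $\Phi(0,0)=\psi(0)$ and $\psi(\sigma_2)=0$.

The last two assertions follow since $\varphi$ decreases on branch 3, while $\varphi-\psi$ increases to the value $\omega(s)$ at $t=\sigma_2$. For $s<s_0$, the zero $\tau_3$ is characterized by $\int_{\tau_3}^{\sigma_2}(\varphi-\psi)'\,dt=\omega(s)$, and the integrand does not depend on $s$. ∎

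Assume from now on that $s\ne s_0$, and let $t$ run from $s$ to $\tau_i$. Then $\varphi\in[0,\pi/4]$, so $c_+>0$ and $c_-\ge0$. By (4.7), $x_2-x_i$ has the sign of $\sigma_i-\sigma_2$, and $y_2>y_i$ except possibly at $\tau_i$.

It follows from (4.5) that $C_t$ moves up and to the left on branch 3, and up and to the right on branch 1. The coordinate $y_2$ moves in the direction opposite to $x_2$. In particular,
$$
0<y_i\le y_2\le x_2 .
$$

Let $K_t$ be the closed quadrant with corner $C_t$ that opens up and to the left on branch 3, and up and to the right on branch 1. These quadrants shrink along each branch. Define
$$
F_3=B_s+2\int_s^{\tau_3}(x_2(t)-x)^+(y-y_3(t))^+\,dt,\qquad
F_1=B_s+2\int_{\tau_1}^s(x-x_2(t))^+(y-y_1(t))^+\,dt,
$$
each integral being taken along its own branch. By (4.4),
$$
F_i=B_s\ \text{ outside }K_s,\qquad F_i=B_t\ \text{ on }\partial K_t,\qquad F_i=B_{\tau_i}\ \text{ on }K_{\tau_i}.\tag{4.8}
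$$

**Proposition 4.4.** *We have $F_1\le Q$ and $F_3\le Q$ on $\Sigma$.*

*Proof.* We verify the hypotheses of Lemma 2.4.

*Admissibility.* By (4.4),
$$
F_3=\big[B_s+2(c_-(\tau_3)-c_-(s))|w|\big]+2\int_s^{\tau_3}g_{x_2,y_3}\,dt,
$$
$$
F_1=\big[B_s+2(c_+(\tau_1)-c_+(s))|z|\big]+2\int_{\tau_1}^sk_{x_2,y_1}\,dt .
$$
The brackets are bilinear functions whose coefficients of $|z|$ and $|w|$ are nonnegative. The integrands are admissible by Propositions 3.2 and 3.4.

By (4.8), $F_i\le\min(W_i,W_2)$ everywhere, and $F_i\le W$ outside $K_s$. It remains to compare $F_i$ with the third function $W_k$ inside $K_s$.

*The inequality $F_1\le W_3$.* For $(x,y)\in K_s$, we use $y_1(t)\ge y_*$ to obtain
$$
\partial_xF_1\le\partial_xB_s(x,y)+2s(y-y_*)=\partial_xB_s(x,y_*)=2\sigma_3x_3(s)\le\partial_xW_3 .
$$
On the left edge of $K_s$ we have $F_1=B_s\le W_3$, and the inequality follows.

*The inequality $F_3\le W_1$.* Put $M=(\gamma_1-\gamma_2)/(\sigma_2-\sigma_1)$. Minimizing $W_1-B_s\ge0$ along the horizontal line through $P_2(s)$ gives
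$$
\frac{\sigma_2}{\sigma_1}x_2^2+y_2^2\le M\qquad\text{at }t=s .
$$
By (4.5), the left side has derivative $2x_2'(\sigma_2x_2/\sigma_1-ty_2/\sigma_2)\le0$. The inequality therefore persists along the branch. Since $y_2\le x_2$, it implies
$$
x_2^2+\frac{\sigma_2}{\sigma_1}y_2^2\le M.\tag{4.9}
$$

By (4.8), it suffices to show $B_t\le W_1$ at points with $0\le y\le x\le x_2(t)$. Let $d=(x+y-x_2-y_2)^+$. We claim that
$$
x^2+y^2\le x_2^2+(y_2+d)^2,\qquad W_2-B_t\ge\sigma_2d^2 .
$$
The first inequality is clear if $x+y\le x_2$. Otherwise, replacing $(x,y)$ by $(x_2,x+y-x_2)$ does not decrease $x^2+y^2$, and $0\le x+y-x_2\le y_2+d$. For the second, if $d>0$ then $\xi\le0<\eta$ in (4.1). Since $t<\sigma_2$, the quadratic form there is at least $\sigma_2(\xi+\eta)^2$.

Using $W_1-W_2=(\sigma_2-\sigma_1)(M-x^2-y^2)$ and minimizing over $d$, we obtain
$$
W_1-B_t\ge\sigma_2d^2+(\sigma_2-\sigma_1)\big(M-x_2^2-(y_2+d)^2\big)\ge(\sigma_2-\sigma_1)\Big(M-x_2^2-\frac{\sigma_2}{\sigma_1}y_2^2\Big).
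$$
This is nonnegative by (4.9). ∎

We now show that laminates attain these bounds.

**Proposition 4.5.** *For $t$ between $s$ and $\tau_i$, we have $R\le B_t$ on the segments $[C_t,P_i(t)]$ and $[C_t,P_2(t)]$. If $s>s_0$, then $R\le B_{\tau_3}$ on the square with opposite corners $P_3(\tau_3)$ and $P_2(\tau_3)$.*

*Proof.* Let $e(t)=\big(R(C_t)-B_t(C_t)\big)^+$. Since $C_s\in I^{13}_s$, Lemma 4.1 gives $e(s)=0$.

Let $t\ne\tau_i$, and let $t'$ be a nearby parameter between $s$ and $t$. The point $Y=(x_2(t'),y_i(t))$ lies on the vertical segment $[C_{t'},P_2(t')]$. Convexity in $y$ therefore gives
$$
R(Y)\le B_{t'}(Y)+e(t').
$$
By (4.4), $B_{t'}(Y)-B_t(Y)=O(|t-t'|^2)$. Moreover, $C_t$ lies on the horizontal segment $[P_i(t),Y]$. Convexity in $x$ now yields
$$
e(t)\le e(t')+O(|t-t'|^2),
$$
uniformly on compact parameter intervals that exclude $\tau_i$. Summing over finer and finer partitions shows $e=0$, and continuity extends this to $\tau_i$. The claim for the segments follows by separate convexity.

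If $s>s_0$, then $c_-(\tau_3)=0$. Hence $B_{\tau_3}$ is symmetric and both contact points lie on the diagonal. The other two corners of the square are $C_{\tau_3}$ and its mirror image. Thus $R\le B_{\tau_3}$ at all four corners, and so on the square. ∎

The proof describes the microstructure. One starts from a simple laminate of materials 1 and 3. One then alternately adds thin layers of material 2, orthogonal to the original ones, and thin layers of material $i$, parallel to them. The square corresponds to the orthogonal arrangement of [1, 11], with this laminate of infinite rank in place of the simple one.

## 5 The relaxed energy

**Theorem 5.1.** *For every $\gamma\in\mathbb R^3$ we have $Q=R$. For $\gamma_1>\gamma_2>\gamma_3$, this function is given on $\Sigma$ as follows. Here its value on $I^{ij}_t$ is $B^{ij}_t$, and its value on $T^{ij}$ is $B^{ij}_{\sigma_i}$.*

* ***(A)*** *If $\lambda\le\Lambda(\sigma_1)$, the pieces are all segments $I^{13}_t$ and $T^{13}$.*
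* ***(B)*** *If $\lambda=\Lambda(s)$ with $0<s<\sigma_1$ and $s\ne s_0$, the pieces are:*
  * *the segments $I^{13}_t$ for $t\le s$;*
  * *the segments $[C_t,P_i(t)]$ and $[C_t,P_2(t)]$ of both branches, with value $B_t$;*
  * *the segments $I^{12}_t$ for $t\ge\tau_1$, and $T^{12}$;*
  * *if $s>s_0$, the square, with value $B_{\tau_3}$;*
  * *if $s<s_0$, the segments $I^{23}_t$ for $t\ge\tau_3$, and $T^{23}$.*
* ***(C)*** *If $\lambda\ge\Lambda(0)$, the pieces are all segments $I^{12}_t$ and $I^{23}_t$, together with $T^{12}$ and $T^{23}$.*

*Outside the listed pieces, $R=W$. The case $s=s_0$ is obtained by continuity in $\gamma$.*

*Proof.* If $\gamma_i\le\gamma_j$ for some $i<j$, replacing material $j$ by material $i$ increases neither energy nor cost. We are then in the classical case of at most two materials [15, 16, 22], where $Q=R$ and the pieces are those of Section 4.1. So let $\gamma_1>\gamma_2>\gamma_3$. By continuity we may exclude $s=s_0$.

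*Step 1: the listed pieces.* Lemma 4.1 and Proposition 4.5 bound $R$ from above by the stated values. We must bound $Q$ from below by the same values.

On the listed $I^{13}_t$ and $T^{13}$, this follows from Lemmas 4.1 and 2.4, since $B^{13}_t\le W$. On the branch segments and the square, it follows from Proposition 4.4 and (4.8).

Consider a listed segment $I^{23}_t$ with $0<t<\sigma_2$. Lowering $\gamma_1$ decreases $\lambda$, and hence increases $s$, without changing $B^{23}_t$. By Lemma 4.3, we can lower $\gamma_1$ until $s<s_0$ and $\tau_3=t$. Since $Q$ is nondecreasing in $\gamma$, Proposition 4.4 gives
$$
Q\ge B^{23}_t\qquad\text{on }\Sigma\cap\{x\le\kappa\sigma_3,\ y\ge\kappa t\}.
$$
This set contains $I^{23}_t$. Letting $t\to\sigma_2$ gives the bound on $T^{23}$, and $t=0$ follows by continuity.

Similarly, for a listed segment $I^{12}_t$ with $0<t<\sigma_1$, we lower $\gamma_3$ until $\tau_1=t$. This gives $Q\ge B^{12}_t$ on $\Sigma\cap\{x\ge\kappa\sigma_1,\ y\ge\kappa t\}$. That set contains $I^{12}_t$ and, in the limit $t\to\sigma_1$, the triangle $T^{12}$.

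Thus $Q=R$ on all listed pieces. In particular, every contact point with $W_k$ on these pieces belongs to $S_k$.

*Step 2: the remaining points.* We show that each horizontal half-line $\{x\ge y\}$ is covered by the pieces and the sets $S_k$, using Lemma 2.3. In case (A), this is immediate: $S_3$ lies to the left of the pieces, and $S_1$ to their right and above them. The same argument covers the heights $y\le y_*$ in case (B).

For larger heights in case (B), let $X_i=x_2(\tau_i)$ on branch $i$. Over $[X_3,X_1]$, the corners $C_t$ form the graph of a function $\underline y$ that first decreases to $y_*$ and then increases. The points $P_2(t)$ form the graph of a decreasing function $\overline y\ge\underline y$. The vertical segments fill the region between these graphs. We have $\overline y(X_1)=\underline y(X_1)$. At the other end, $\overline y(X_3)=\underline y(X_3)$ if $s<s_0$, and $\overline y(X_3)=X_3$ if $s>s_0$.

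At each height $y\in[y_*,\overline y(X_3)]$, this region meets the half-line in a nonempty interval. The part to its left is covered by a horizontal segment of branch 3 and $S_3$, or by the square. If $y\le\overline y(X_1)$, the part to its right is covered by a horizontal segment of branch 1 and $S_1$, and we are done. Otherwise the right endpoint of the interval lies in $S_2$.

Let $(d,d)\in S_2$ be the upper corner of the square if $s>s_0$, and the top of $T^{23}$ if $s<s_0$. In the latter case, $S_3$, the segments $I^{23}_t$ and $T^{23}$ handle the heights between $\overline y(X_3)$ and $d$. So at every height in $(\overline y(X_1),d]$, the half-line is covered from the diagonal up to a point of $S_2$.

Let $(d',d')\in S_2$ be the lower left vertex of $T^{12}$. At heights in $[\overline y(X_1),d']$, the half-line is covered from a point of $S_2$ to infinity by some $I^{12}_t$ and $S_1$. At heights above $d'$, it is covered entirely by $T^{12}$ and $S_1$. For $d\le y\le d'$, the point $(y,y)$ lies in $S_2$ by convexity. Any remaining gap therefore lies between two points of $S_2$, and so belongs to $S_2$.

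In case (C), the last two paragraphs apply from height $0$ on, with $(d,d)$ the top of $T^{23}$. ∎

## 6 The G-closure and optimal design

### 6.1 Proof of Theorem 2.1

The implication (2)⇒(1) is (H1). The implication (1)⇒(3) follows from (H2), (H3) and Theorem 5.1, applied to both triples of conductivities.

For (3)⇒(2), we use a separation argument in the spirit of [10]. The set
$$
L^+=L+\big([0,\infty)^2\times\{0\}\big)
$$
is closed. It is also convex, because layering two tensors gives entries no larger than their arithmetic means. Inequalities (2.1) say that $(a,b,\theta)$ cannot be separated from $L^+$. Hence there is $(a',b',\theta)\in L$ with $a'\le a$ and $b'\le b$.

Taking reciprocals maps $L$ onto the corresponding set for the reciprocal conductivities. The second family of inequalities therefore gives $(a'',b'',\theta)\in L$ with $a''\ge a$ and $b''\ge b$. In addition, $L$ contains the simple laminates $(\underline\sigma,\overline\sigma,\theta)$ and $(\overline\sigma,\underline\sigma,\theta)$.

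In the coordinates $(1/a,b)$, these four points lie in the four closed quadrants around $(1/a,b)$. The section of $L$ at $\theta$ is convex in these coordinates, so it contains $(a,b,\theta)$. ∎

### 6.2 Proof of Theorem 2.2

Let $\sigma_-(\theta)=\min\{a:(a,a,\theta)\in L^+\}$. By the preceding proof and duality, it suffices to show $\sigma_-=\sigma_L$. Since $L^+$ is convex and symmetric,
$$
R(x,x)=\min_\theta\big(2x^2\sigma_-(\theta)+\gamma\cdot\theta\big).
$$
Define $\tilde R(x)$ by the same formula with $\sigma_L$ in place of $\sigma_-$. Both $\sigma_-$ and $\sigma_L$ are convex and lower semicontinuous on $\Theta$. It is therefore enough to prove $\tilde R(x)=R(x,x)$ for all $x$ and $\gamma$.

Let $\lambda=\Lambda(s)$ with $s\in[s_0,\sigma_1]$, and put $t=t(s)$. Let $B^s$ be the function (4.3) for $i=3$ with $\varphi=0$ at this $t$. For $s_0<s<\sigma_1$ it is $B_{\tau_3}$. For $s=s_0$ it is $B^{23}_{\sigma_2}$, and for $s=\sigma_1$ it is $B^{13}_{\sigma_1}=B^{12}_{\sigma_1}$.

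For $p\ge q$ we have $(p-x)^+(x-q)^+\ge(p-x)(x-q)$. Thus $F_3\ge B_{\tau_3}$ on the diagonal. By Proposition 4.4 and continuity in $s$, we get $R(x,x)\ge B^s(x,x)$. Moreover,
$$
B^s(x,x)-\gamma\cdot\theta=2\rho\Delta_+x-2tx^2-\frac{\rho^2}2\big(\sigma_2+t+(\sigma_3-\sigma_2)m\big).
$$
For fixed $s$, the scale $\rho>0$ is free, and the maximum of this expression over $\rho$ is $2x^2$ times the expression in braces in (2.2). This shows that $\sigma_-\ge\sigma_L$, and hence $\tilde R(x)\le R(x,x)$. It also shows that $\tilde R(x)\ge B^s(x,x)$ whenever $\lambda=\Lambda(s)$.

Consequently $\tilde R=R$ on the diagonal of the square. The same holds on the diagonal of each triangle that occurs in Theorem 5.1. Indeed, we may lower the price $\gamma_k$ of the absent material until $\lambda=\Lambda(s_0)$ for $T^{23}$, or until $\lambda=\Lambda(\sigma_1)$ for $T^{12}$ and $T^{13}$, and $\tilde R$ is nondecreasing in $\gamma$.

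The rest of the diagonal consists of intervals on which $R=W_k$ for a single $k$. Equality extends to them because $\tilde R$ is concave in $x^2$, $\tilde R(0)=\min_k\gamma_k$, and $\tilde R(x)-W_1(x,x)$ is nondecreasing. ∎

### 6.3 Vanishing regularization

**Corollary 6.1.** *As $\beta\to0$, the minimal value of $(\mathrm P_\beta)$ converges to that of*
$$
\left\{\begin{aligned}
&\min_{A,\theta}\ \frac12\sum_{k=1}^n\|v_k-\bar v_k\|_{L^2(\Omega)}^2+\alpha\int_\Omega\sum_{i=1}^3g(\sigma_i)\theta_i\\
&\text{s.t.}\quad-\operatorname{div}(A\nabla v_k)=f_k,\quad v_k\in H_0^1(\Omega),\quad(a,b,\theta)\in L\ \text{ a.e.},
\end{aligned}\right.
$$
*where $a,b$ are the eigenvalues of the symmetric matrix field $A$. Along subsequences, minimizers of $(\mathrm P_\beta)$ H-converge to minimizers of this problem.*

*Proof.* Designs are relatively compact with respect to H-convergence together with weak-$*$ convergence of the phase indicators. Their limits are exactly the pairs with $A\in G_\theta$ a.e. [3, Section 2.1]. By Theorem 2.1, this is the stated constraint. The first two terms of the objective are continuous under this convergence, which gives the lower limit. Every measurable design is an $L^1$ limit of designs of bounded variation, which gives the upper limit. The statement on minimizers follows from the two limits. ∎

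## 7 Conclusion

For three isotropic conductors in the plane, orthogonal laminates generate the whole G-closure, and the optimal bounds are explicit up to one type of elliptic integral. This identifies the limit of total variation regularized three-material design for any number of loads. The inequalities of Section 3 do not depend on the number of materials, but the construction of matching laminates does. The present argument does not settle the case of four or more materials, including designs with intermediate values as in [9], or that of three dimensions.
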